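\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\bbox{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newtheorem{thm}{}[section]

\title{The coarse Menger conjecture at distance two,\\ and a counterexample of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The coarse Menger conjecture proposed that if a graph has no $k$ paths between two sets $S,T$ that are pairwise at
distance at least $c$, then $k-1$ balls of bounded radius meet every $S$--$T$ path. Nguyen, Scott and Seymour showed that
when $c=k=3$, no bounded number of balls is enough. The graphs they used for this have unbounded degree, and the case $c=2$
was left open.

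We address both points. First, there are graphs of maximum degree four with arbitrarily many vertex-disjoint $S$--$T$ paths,
but with no three $S$--$T$ paths pairwise at distance at least three. (At distance four, maximum degree three suffices.)
Second, when $c=2$ the conjecture is true, for every $k$ and in its original form. Consequently it
holds for a pair $(k,c)$ if and only if $k\le 2$ or $c\le 2$.
\end{abstract}

\section{Introduction}

Let $S,T$ be sets of vertices of a finite graph $G$. By Menger's theorem~\cite{menger}, either there are $k$ vertex-disjoint
$S$--$T$ paths, or some $k-1$ vertices meet every $S$--$T$ path. What should replace this when the paths must be far apart?
Albrechtsen, Huynh, Jacobs, Knappe and Wollan~\cite{ahjkw}, and Georgakopoulos and Papasoglu~\cite{gp}, suggested
replacing vertices by balls.\footnote{The {\em ball} of radius $\ell$ with centre $x$ is the set of vertices at distance at
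most $\ell$ from $x$. The distance between two paths is the least distance between a vertex of one and a vertex of the other.}

\begin{thm}\label{conj}
{\bf Coarse Menger conjecture (false in general):} Given $k,c\ge 1$, there is a radius $\ell$ such that, for every graph $G$
and all $S,T\subseteq V(G)$, one of the following holds:
\begin{itemize}
\item some $k$ paths between $S$ and $T$ are pairwise at distance at least $c$;
\item some set of at most $k-1$ balls of radius $\ell$ meets every $S$--$T$ path.
\end{itemize}
\end{thm}
The case $k=2$ was proved in~\cite{ahjkw,gp}. Nguyen, Scott and Seymour~\cite{nss1} disproved the case $c=k=3$, and
then in~\cite{nss4} they disproved the {\em weak} conjecture, in which the number of balls may be any function of $k$ and $c$:

\begin{thm}\label{nss}
Given $\ell,m\ge1$, there is a graph with sets $S,T$ of vertices, such that no three $S$--$T$ paths are pairwise at distance
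at least three, and no $m$ balls of radius $\ell$ meet every $S$--$T$ path.
\end{thm}

Later work has concentrated on special classes. Conjecture~\ref{conj} holds for graphs of bounded path-width~\cite{dnss},
and for graphs whose cycle space is generated by cycles of bounded length~\cite{albrechtsen}. The weak conjecture holds for
graphs of bounded genus~\cite{bpp}, and in every proper minor-closed class~\cite{liu}.

Two questions from~\cite{nss4} are not answered by these results. The first is whether \ref{nss} needs large degrees. The
examples in~\cite{nss4} can be arranged to have only one vertex of large degree, but that vertex is essential to them.
Indeed, Hendrey, Norin, Steiner and Turcotte~\cite{hnst} had conjectured that for all $c,\Delta$ there exists $C$ such that, in a graph
of maximum degree at most $\Delta$, the existence of $Ck$ disjoint $S$--$T$ paths forces $k$ such paths pairwise at distance at least $c$.
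We disprove this.

\begin{thm}\label{main1}
Let $(c,\Delta)$ be $(3,4)$ or $(4,3)$. For every $m\ge 1$ there is a graph $G$ with maximum degree at most $\Delta$, and
$S,T\subseteq V(G)$, such that:
\begin{itemize}
\item there are $m$ vertex-disjoint $S$--$T$ paths; and
\item no three $S$--$T$ paths are pairwise at distance at least $c$.
\end{itemize}
\end{thm}
A ball of radius $\ell$ in such a graph has fewer than $4^{\ell+1}$ vertices, so \ref{nss} holds with maximum degree four.

The second question is whether ``distance at least three'' in \ref{nss} can be lowered to two. When $c=2$ we are
asking for disjoint paths with no edges between them. Here the weak conjecture was known for graphs of bounded degree, and
for graphs excluding a topological minor, by Gartland, Korhonen and Lokshtanov~\cite{gkl} and by~\cite{hnst}. For general
graphs, as far as we know, even the weak conjecture was open for every $k\ge3$. We prove the full conjecture.

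\begin{thm}\label{main2}
For every $k\ge1$ there exists $\ell=2^{O(k^2\log k)}$ such that, for every graph $G$ and all $S,T\subseteq V(G)$, one of the
following holds:
\begin{itemize}
\item some $k$ paths between $S$ and $T$ are pairwise at distance at least two;
\item some set of at most $k-1$ balls of radius $\ell$ meets every $S$--$T$ path.
\end{itemize}
\end{thm}
Thus \ref{conj} is true when $k\le2$ or $c\le2$. For every other pair $(k,c)$, even the weak conjecture fails, and it
fails in graphs of maximum degree four.

We prove \ref{main1} in section 2, and \ref{main2} in sections 3--5. The two proofs are independent, and the only
theorem of graph theory that we assume is Menger's, for digraphs.

Several ideas are borrowed. The counterexample of~\cite{nss1} can be built by repeatedly joining two copies of a graph with a twist
and adding a new root; this description appears in work of Albrechtsen, Distel and Georgakopoulos~\cite{adg}. We use a version of
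that operation. What we add is a non-crossing invariant, which lets us send new paths through the old roots. For \ref{main2}, we start
from a neighbourhood of a shortest path, as in the proofs for $k=2$, and we alternate contraction with deletion, as in~\cite{hnst}.
We also use residual networks~\cite{ff}, and a shifting argument in the style of Baker~\cite{baker}.

\section{The counterexample}

In this section, two paths are {\em far} if their distance is at least three. Paths that are far in a graph are also far in every
subgraph that contains them.

Consider a quadruple $(G,r,S,T)$, where $G$ is a graph, $r$ is a vertex called the {\em root}, and $S=(s_1,\ldots,s_p)$ and
$T=(t_1,\ldots,t_q)$ are nonempty sequences of vertices of degree one. These $p+q+1$ vertices are required to be distinct, and we call them
{\em terminals}. Two paths {\em cross} if their ends are four distinct terminals, and the ends of one alternate with the ends of
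the other in the circular order
$$s_1,\ldots,s_p,\ r,\ t_q,\ldots,t_1.$$
The quadruple is a {\em gadget}, of {\em type} $(p,q)$, if:
\begin{itemize}
\item[(G1)] no two far paths cross; and
\item[(G2)] whenever two $S$--$T$ paths are far, one of them contains $r$.
\end{itemize}
In that case its {\em reflection} $(G,r,T,S)$ is also a gadget. We need two more ways to make gadgets.

\begin{thm}\label{extend}
Let $(G,r,S,T)$ be a gadget of type $(p,q)$. Add a new vertex $s_{p+1}$, joined to $r$ by a new path of length two, and append it to $S$.
The result is a gadget.
\end{thm}
\Proof
Let $P,Q$ be far paths, each between two distinct terminals. If neither has the end $s_{p+1}$ then both lie in $G$, and there is
nothing to check. Suppose that $s_{p+1}$ is an end of $P$. Then $P$ contains $r$, so (G2) holds for this pair.
If $P,Q$ cross, then $r$ is not an end of $P$, because $s_{p+1},r$ are consecutive in the circular order. So deleting the two
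new vertices from $P$ gives a path of $G$ that crosses $Q$ and is far from it, which is impossible. This proves \ref{extend}.~\bbox

We call this gadget the {\em extension} of the original. In the next statement, note the reversal of order.

\begin{thm}\label{product}
Let $(G_1,r_1,S,(v_1,\ldots,v_n))$ and $(G_2,r_2,(v_n,\ldots,v_1),T)$ be gadgets, whose only common vertices are
$v_1,\ldots,v_n$. Let $G$ be obtained from $G_1\cup G_2$ by adding a new vertex $r$ adjacent to $r_1$ and $r_2$. Then $(G,r,S,T)$ is a gadget.
\end{thm}
\Proof
Let $S=(s_1,\ldots,s_p)$, $T=(t_1,\ldots,t_q)$, $W=\{v_1,\ldots,v_n\}$ and $H=G_1\cup G_2$.

\claim{1}{If $P,Q$ are far paths of $H$, then their ends do not alternate in the circular order
$s_1,\ldots,s_p,\ r_1,\ t_1,\ldots,t_q,\ r_2$.}

Suppose that they do. Place these vertices, in this order, on the boundary of a closed disc. Divide the disc into two closed regions $D_1,D_2$
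by an arc that separates $S\cup\{r_1\}$ from $T\cup\{r_2\}$, with $S$ in $D_1$. Place $v_n,\ldots,v_1$ in order along the interior of this arc, starting from its end between
$r_1$ and $t_1$. For $i=1,2$, the terminals of $G_i$ now lie around $D_i$ in the circular order of that gadget, up to reversal.
Fix a homeomorphism from each $D_i$ to a round disc.

Cut $P$ and $Q$ at their vertices in $W$. Each piece is a path of some $G_i$ between two of its terminals; draw it in $D_i$ as
the curve corresponding to a straight chord. By (G1), a piece of $P$ and a piece of $Q$ in the same $G_i$ do not cross, so their
drawings are disjoint. Drawings in different regions can meet only at their ends. Thus we have disjoint curves in the disc
joining alternating pairs of boundary points, contrary to the Jordan curve theorem. This proves (1).

\claim{2}{$(G,r,S,T)$ satisfies {\rm (G2)}.}

Suppose that $P,Q$ are far $S$--$T$ paths, and neither contains $r$. Each includes an $S$--$W$ path of $G_1$ and a $W$--$T$ path of $G_2$.
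By (G2) for $G_1$ and $G_2$, both $r_1$ and $r_2$ belong to $P\cup Q$. They have distance at most two, so they belong to the same path,
say $P$. But then $Q$ and the subpath of $P$ between $r_1,r_2$ contradict (1). This proves (2).

\medskip

It remains to check (G1). Suppose that $P,Q$ are far and cross. Assume first that neither contains $r$. By (2), they are not both
$S$--$T$ paths, and so one of $S,T$ contains at least three of their four ends. Reversing the order of $T$ does not affect whether such
ends alternate, and this contradicts (1).

So we may assume that $r\in V(P)$, and hence $Q$ contains none of $r,r_1,r_2$. Some end $x\ne r$ of $P$ lies between the ends of
$Q$ in the linear order $t_q,\ldots,t_1,s_1,\ldots,s_p$. By reflecting if necessary, we may assume that $x=s_i$. Then one end of $Q$ is $s_j$ for some $j>i$.
Let $P'$ be the subpath of $P$ from $x$ to $r$, with $r$ deleted; it is a path of $H$ from $s_i$ to $r_1$ or $r_2$.

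If the other end of $Q$ is $s_h$ with $h<i$, then $P',Q$ contradict (1). So the other end is in $T$. Now (1) implies that $P'$ does not
contain $r_1$, and so it ends at $r_2$. Hence $P'$ and $Q$ both include $S$--$W$ paths of $G_1$, and neither contains $r_1$,
contrary to (G2) for $G_1$. This proves \ref{product}.~\bbox

Given gadgets $A,B$ of types $(p,n)$ and $(n,q)$, we write $A*B$ for the gadget of type $(p,q)$ that \ref{product} makes from
copies of them.

\bigskip
\noindent{\bf Proof of \ref{main1}.}\ \
Let $\Gamma_1$ be a path of length four, rooted at its middle vertex, with $S,T$ consisting of its two ends. It is trivially a gadget.
Given a gadget $\Gamma_m$ of type $(m,m)$, define
$$A=\Gamma_m*\Gamma_m,\qquad B=A^+*A,\qquad \Gamma_{m+1}=B*\overline{B},$$
where $A^+$ is the extension of $A$ and $\overline B$ is the reflection of $B$. Then $B$ has type $(m+1,m)$, and
$\Gamma_{m+1}$ is a gadget of type $(m+1,m+1)$.

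We claim that $\Gamma_m$ has $m$ disjoint $S$--$T$ paths. If so, they use all of $S\cup T$, and so copies of them can be concatenated.
This gives $m$ disjoint $S$--$T$ paths in $A$ avoiding its root. In $B$ it gives $m$ disjoint $S$--$T$ paths, together with a path disjoint
from them that runs from $s_{m+1}$ through the root of $A^+$ to the root of $B$. Joining these to their reflections gives $m+1$ disjoint $S$--$T$ paths in
$\Gamma_{m+1}$, and the claim follows by induction. On the other hand, among three pairwise far $S$--$T$ paths, two would avoid the root,
contrary to (G2).

Call a vertex of $\Gamma_m$ a {\em node} if it was a root at some stage. The nodes induce a complete binary tree, whose leaves have
degree at most three in $\Gamma_m$. All other vertices have degree at most two, and every path between two nodes with no internal node is either an edge of the
tree or has length four. Thus $\Gamma_m$ has maximum degree at most four, which proves the case $(c,\Delta)=(3,4)$.

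The vertices of degree four are the roots of the copies of $A^+$, at the various stages. Their heights in the tree are congruent modulo three, and no two are
siblings. So they are pairwise at distance at least three. Split each of them into two adjacent vertices of degree three, forming $G$.
There are still $m$ disjoint $S$--$T$ paths. A path of $\Gamma_m$ of length at most two contains at most one split vertex, and so two paths at distance at least four
in $G$ yield far paths in $\Gamma_m$. This gives the case $(4,3)$, and proves \ref{main1}.~\bbox

\section{Networks}

We will prove \ref{main2} by finding one path and passing to the residual network, so we must allow some directed arcs.
A {\em network} is a quadruple $\cN=(D,G,s,t)$, where:
\begin{itemize}
\item $D$ is a finite digraph with no loops or parallel arcs, and $G$ is a graph with the same vertex set;
\item for every edge $uv$ of $G$, both $uv$ and $vu$ are arcs of $D$; and
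\item $s,t$ are distinct vertices, isolated in $G$, such that no arc has head $s$ or tail $t$, and $st$ is not an arc.
\end{itemize}
Arcs that come from edges of $G$ are {\em short}, and the others are {\em long}. Vertices other than $s,t$ are {\em internal}.
A {\em route} is a directed path of $D$ from $s$ to $t$. Distances, balls and connectedness always refer to $G$, so they ignore long arcs.
The {\em diameter} of a set of vertices is the greatest distance in $G$ between two of its members.

A subdigraph $F$ of $D$ is {\em $(k,\rho)$-robust} if for every choice of at most $k$ balls of radius $\rho$ with internal centres, some route
in $F$ is disjoint from them all. We stress that these are balls of $G$, whatever $F$ is. The network is $(k,\rho)$-robust if $D$ is.
Routes are {\em independent} if they are pairwise internally disjoint and no edge of $G$ joins two of them. We will show:

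\begin{thm}\label{netthm}
For each $k\ge0$ there exists $\ell_k$ such that every $(k,\ell_k)$-robust network has $k+1$ independent routes. Moreover, we may take
$\ell_k=2^{O(k^2\log k)}$.
\end{thm}
To deduce \ref{main2}, replace each edge by two opposite arcs, add vertices $s,t$, add arcs from $s$ to $S$ and from $T$ to $t$, and apply
\ref{netthm} with $k-1$ in place of $k$.

The rest of this section sets up three tools: contraction, residual networks, and cells.

Let $\cK$ be a family of disjoint connected sets of internal vertices. We write $\cN/\cK$ for the network obtained by
contracting each member of $\cK$ to a vertex, in both $D$ and $G$, discarding loops and duplicates. To {\em collapse} $\cK$ means to form
$\cN/\cK$ and then delete all edges incident with the new vertices, keeping their arcs (which become long).

\begin{thm}\label{contract}
Suppose that every member of $\cK$ has diameter at most $d$.
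\begin{itemize}
\item If $\cN$ is $(k,(\rho+1)(d+1))$-robust, then $\cN/\cK$ is $(k,\rho)$-robust.
\item If $\cN$ is $(k,\rho)$-robust and $\rho\ge d$, then collapsing $\cK$ gives a $(k,\rho)$-robust network.
\end{itemize}
\end{thm}
\Proof
The preimage of a ball of radius $\rho$ lies in a ball of $G$ of radius $(\rho+1)(d+1)$ in the first case, and of radius $\rho$ in the second.
Also, the image of a route includes a route. This proves \ref{contract}.~\bbox

Now let $P$ be a route, with vertices $s=p_0,p_1,\ldots,p_n,p_{n+1}=t$ in order, and suppose that {\em all its vertices are isolated in $G$}.
Define $\sigma(p_i)=p_{i-1}$ for $1\le i\le n+1$, and $\sigma(v)=v$ for $v\notin V(P)$. For a subdigraph $F$ of $D$ that includes $P$, let
$F^P$ be the digraph on $V(D)\setminus\{t\}$ with the arcs
\begin{itemize}
\item $u\sigma(v)$, for each arc $uv$ of $F$ not in $P$; and
\item $p_ip_{i-1}$, for $1\le i\le n$,
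\end{itemize}
except that arcs with head $s$ or tail $p_n$ are omitted. Then $\cN^P=(D^P,G\setminus t,s,p_n)$ is a network, the {\em residual network}.
Conversely, for a subdigraph $F$ of $D^P$, let $F^+$ consist of $P$ and all arcs $uv$ of $D$ such that $u\sigma(v)$ is an arc of $F$.
Thus $(F^+)^P$ includes $F$.

\begin{thm}\label{residual}
Let $P$ be as above, let $F$ be a subdigraph of $D$ including $P$, and let $k\ge1$. Then $F$ is $(k,\rho)$-robust in $\cN$ if and only if
$F^P$ is $(k-1,\rho)$-robust in $\cN^P$.
\end{thm}
\Proof
Let $O$ be a set of vertices containing $s$ and neither of $p_n,t$. Let $I$ consist of $O$ and the heads of all arcs of $F$ with tail in $O$, and
define $I'$ in the same way from $F^P$. We claim that $I'=\sigma(I\setminus\{s\})$. Indeed, each $u\in O\setminus V(P)$ contributes itself to
both sides. Each $p_i\in O$ contributes $p_i$, and also $p_{i-1}$ if $i>0$, to both sides. Each arc $uv$ of $F$ not in $P$ with $u\in O$ contributes $\sigma(v)$ to both sides.
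There are no other contributions.

In particular, $t\notin I$ if and only if $p_n\notin I'$. When this holds, call $I\setminus O$ a {\em cut} of $F$, and $I'\setminus O$ the corresponding cut of $F^P$.
These two cuts have the same vertices outside $P$, and the second has exactly one vertex fewer in $P$. The vertices of $P$ are isolated in $G$. So the first cut can be covered by $k$ balls of
radius $\rho$ if and only if the second can be covered by $k-1$.

Finally, in either digraph, a set $Y$ of internal vertices meets every route if and only if it includes a cut. (For ``only if'', let $O$ be the set of vertices reachable
from $s$ without meeting $Y$.) This proves \ref{residual}.~\bbox

For the third tool, let $\cN$ be any network with a route, and let $\Lambda\ge1$ be an integer. Give short arcs weight $1$ and long arcs weight $\Lambda$.
Let $P$ be a route of minimum weight; we say $P$ is {\em $\Lambda$-shortest}. Let $g(v)$ be the minimum weight of a directed path from $s$ to $v$, and let
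$f(v)$ be the distance in $G$ from $v$ to the interior of $P$. (These may be infinite, but $g(v)$ is finite if $f(v)$ is.) Both $f$ and $g$ change
by at most one along an edge. For integers $L\ge0$, $M\ge1$ and $a$, the {\em $(L,M,a)$-cells} are the vertex sets of the components of the subgraphs of $G$ induced on the sets
$$\{v:\ f(v)\le L,\ \ a+jM\le g(v)<a+(j+1)M\}\qquad(j\in\mathbb Z).$$
They are disjoint connected sets of internal vertices, and they cover the interior of $P$. A {\em geodesic} means a shortest path between its ends.

\begin{thm}\label{cells}
If $\Lambda\ge M+2L$, then every $(L,M,a)$-cell has diameter less than $M+4L$, and its intersection with $P$ is either empty or a subpath of $P$ that is a geodesic of $G$.
\end{thm}
\Proof
Let $p,q$ be internal vertices of $P$. The subpath between them has weight $|g(p)-g(q)|$. If this is less than $\Lambda$, then all its arcs are short, and so it is a geodesic of $G$.
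Since $g$ increases along $P$, the second assertion follows. If $u,v$ belong to the same cell, choose internal vertices $p,q$ of $P$ within distance $L$ of $u,v$ respectively. Then
$|g(p)-g(q)|<M+2L$, and so $u,v$ have distance less than $M+4L$. This proves \ref{cells}.~\bbox

\section{A robust subdigraph of bounded degree}

Define $N_0=1$ and $N_k=3(2k+1)(N_{k-1}+1)$ for $k\ge1$; so $N_k=2^{O(k\log k)}$. The next result is the main step. It will be important that $N_k$ does not depend on the radius.

\begin{thm}\label{sparse}
Let $k,\rho\ge0$, and let $\cN$ be a $(k,(10k+1)(2\rho+1))$-robust network. Then $D$ has a $(k,\rho)$-robust subdigraph in which every
internal vertex has indegree and outdegree at most $N_k$.
\end{thm}
\Proof
We use induction on $k$. When $k=0$ any route will do, so let $k\ge1$. Let $w=2\rho+1$, and let $P$ be a $(6k+1)w$-shortest route. For $0\le a\le 2k$, let
$\cK_a$ be the set of $(aw,(2k+1)w,aw)$-cells. By \ref{cells}, all these cells have diameter less than $(10k+1)w$.

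\claim{1}{For any $k$ balls of radius $\rho$, there exists $a\in\{0,\ldots,2k\}$ such that each of the balls is either included in a member of $\cK_a$, or disjoint from all members of $\cK_a$.}

Let $B$ be one of the balls. If $f$ is infinite on $B$ then $B$ meets no cell. Otherwise, the values of $f$ on $B$ lie in an interval of $w$ integers, and so do the values of $g$.
Hence there is at most one $a$ such that $f$ takes both the values $aw$ and $aw+1$ on $B$. There is also at most one $a$ such that $g$ takes both the values $j-1$ and $j$ on $B$ for
some $j\equiv aw$ modulo $(2k+1)w$. Since $B$ is connected, it has the required property for every other $a$. The $k$ balls exclude at most $2k$ values in total. This proves (1).

\medskip

Fix $a$, and let $\cN_a$ be obtained by collapsing $\cK_a$. By \ref{contract} it is $(k,(10k+1)w)$-robust. By \ref{cells}, the image of $P$ is a route $P_a$ of $\cN_a$, and all its vertices are isolated.
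By \ref{residual}, the residual network of $\cN_a$ with respect to $P_a$ is $(k-1,(10k+1)w)$-robust. By induction it has a $(k-1,\rho)$-robust subdigraph $F_a$ with indegrees and outdegrees at most $N_{k-1}$ at its internal vertices.

By \ref{residual} again, $F_a^+$ is $(k,\rho)$-robust in $\cN_a$. Every internal vertex of $\cN_a$ has indegree and outdegree at most $N_{k-1}+1$ in $F_a^+$. (Here we use that $F_a$ has no arcs into the source, or out of the sink, of the residual network.)

Now we undo the contraction. For each arc of $F_a^+$, choose an arc of $D$ that maps to it. For each $K\in\cK_a$, fix $z_K\in K$. For each chosen arc with head in $K$, take a directed path
in $G[K]$ from that head to $z_K$; and for each chosen arc with tail in $K$, take a directed path in $G[K]$ from $z_K$ to that tail. Let $H_a$ be the union of the chosen arcs and all these paths.
At most $2(N_{k-1}+1)$ paths are taken in each cell, so internal vertices have indegree and outdegree at most $3(N_{k-1}+1)$ in $H_a$. Every route of $F_a^+$ {\em lifts} to $H_a$: that is,
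there is a route of $H_a$ all of whose vertices map into it.

Let $H=H_0\cup\cdots\cup H_{2k}$. It satisfies the degree bound, and we must check that it is $(k,\rho)$-robust. Given at most $k$ balls of radius $\rho$, choose $a$ as in (1).
A ball included in a cell maps to a single vertex of $\cN_a$, and a ball disjoint from all the cells is also a ball of radius $\rho$ in $\cN_a$. So some route of $F_a^+$ avoids the images of
all the balls, and its lift avoids the balls themselves. This proves \ref{sparse}.~\bbox

\section{Paths at distance two}

The subdigraph in \ref{sparse} need not be induced, so it does not give independent routes directly. Instead we use it to decide which vertices to delete near one route.

A {\em subnetwork} of $(D,G,s,t)$ is a network $(D',G',s,t)$ in which $D'$ is a subdigraph of $D$ and $G'$ is an {\em induced} subgraph of $G$. Routes that are independent in a subnetwork are independent
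in the original network. (This is the step with no analogue at distance three, since a deleted vertex might have neighbours in two of the routes.)

An internal vertex is {\em plain} if it is joined by arcs, in either direction, to at most two other vertices. A route through a plain vertex contains all its neighbours. Hence an edge that joins two internally disjoint routes has no plain end.
Also, a plain vertex remains plain in every subnetwork that contains it.

Throughout this section $k\ge1$ is fixed, and we write
$$N=N_k,\qquad C=15N^2,\qquad L=C+1,\qquad M=4C+6,\qquad \Lambda=M+2L,$$
$$\phi(\rho)=(8C+10)\bigl((10k+1)(2\rho+1)+1\bigr).$$

\begin{thm}\label{thin}
Let $\cN=(D,G,s,t)$ be $(k,\phi(\rho))$-robust, let $P$ be a $\Lambda$-shortest route, and let $a$ be an integer. Then there is a $(k,\rho)$-robust subnetwork $\cN'$ including $P$, with the following property.
For each $(L,M,a)$-cell $K$ of $\cN$, at most $C$ vertices of $\cN'$ belong to $K$, have all their $G$-neighbours in $K$, and are not plain in $\cN'$.
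\end{thm}
\Proof
Let $\cK$ be the set of $(L,M,a)$-cells. They have diameter at most $8C+9$, by \ref{cells}. So by \ref{contract} and \ref{sparse}, $\cN/\cK$ has a $(k,\rho)$-robust subdigraph $F$ in which internal vertices have indegree and outdegree at most $N$.
For each arc of $F$, choose an arc of $D$ that maps to it.

Let $K\in\cK$, and let $x_1,\ldots,x_n$ be the ends in $K$ of chosen arcs; thus $n\le2N$. Let $Y_0=K\cap V(P)$, unless this is empty and $n>0$, in which case let $Y_0=\{x_1\}$.
For $i=1,\ldots,n$ in turn, define $Y_i$ as follows. If $x_i\in Y_{i-1}$, let $Y_i=Y_{i-1}$. Otherwise take a shortest path of $G[K]$ from $x_i$ to $Y_{i-1}$, let $R_i$ be obtained from it by deleting its last vertex, and let
$Y_i=Y_{i-1}\cup V(R_i)$. Put $Y_K=Y_n$. This set is connected or empty.

\claim{1}{At most $6N^2+5N$ vertices have degree three or more in $G[Y_K]$.}

The set $Y_K$ is partitioned into geodesics of $G[K]$, namely $Y_0$ (by \ref{cells}) and the paths $R_i$. Each is induced, and every vertex of $K$ has at most three neighbours in each.
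Only the last vertex of $R_i$ has neighbours in $Y_{i-1}$, and it has at most $3i$ of them. A vertex of degree at least three is an end of an edge between two of these geodesics, so the number of such vertices is at most
$\sum_{i=1}^{2N}(3i+1)=6N^2+5N$. This proves (1).

\medskip

Let $U$ consist of the sets $Y_K$ $(K\in\cK)$ and all vertices in no cell. Let $\cN'$ be the subnetwork with graph $G[U]$ whose arcs are the short arcs with both ends in $U$, the chosen arcs, and the arcs of $P$.
Since the nonempty sets $Y_K$ are connected, every route of $F$ lifts to $\cN'$. Each ball of $G[U]$ maps into a ball of $\cN/\cK$ with the same radius. So $\cN'$ is $(k,\rho)$-robust.

Finally, suppose that $v\in Y_K$ has all its $G$-neighbours in $K$, and is not plain in $\cN'$. Then $v$ is one of $x_1,\ldots,x_n$, or an end of the subpath of $P$ in $K$, or one of the vertices counted in (1).
There are at most $6N^2+7N+2\le C$ such vertices. This proves \ref{thin}.~\bbox

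This gives no control at the boundaries of the cells, so we apply it twice, with the boundaries in different places.

\begin{thm}\label{clean}
Every $(k,\phi(\phi(\rho)))$-robust network has a $(k,\rho)$-robust subnetwork with a route $P$, such that in this subnetwork, every connected set of non-plain internal vertices that meets $P$ has at most $C$ members.
\end{thm}
\Proof
Let the network be $\cN_0$, and let $P$ be a $\Lambda$-shortest route. Apply \ref{thin} with $a_1=0$, to obtain a $(k,\phi(\rho))$-robust subnetwork $\cN_1$. In $\cN_1$, the route $P$ is still $\Lambda$-shortest, and the values of $g$ on $P$ are unchanged.
Apply \ref{thin} to $\cN_1$ and $P$ with $a_2=2C+3$, to obtain a $(k,\rho)$-robust subnetwork $\cN_2$.

Suppose that $\cN_2$ does not have the required property. Then it has a connected set $Z$ of exactly $C+1$ non-plain internal vertices, containing some $p\in V(P)$.
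There are $2C+3=M/2$ integers between $g(p)-C-1$ and $g(p)+C+1$ inclusive. So for some $i\in\{1,2\}$, they all lie in one interval of the form $[a_i+jM,\,a_i+(j+1)M)$.
Since $L=C+1$, the ball of $\cN_{i-1}$ with centre $p$ and radius $C+1$ is included in an $(L,M,a_i)$-cell of $\cN_{i-1}$. This ball contains $Z$ and all neighbours of $Z$ in the graph of $\cN_{i-1}$.
But no vertex of $Z$ is plain in $\cN_i$, contrary to the choice of $\cN_i$. This proves \ref{clean}.~\bbox

\noindent{\bf Proof of \ref{netthm}.}\ \
We use induction on $k$, with $\ell_0=0$. For $k\ge1$, let $\rho=\max(\ell_{k-1},C)$ and $\ell_k=\phi(\phi(\rho))$. Since $C=2^{O(k\log k)}$, it follows that $\ell_k=2^{O(k^2\log k)}$.

By \ref{clean}, it suffices to find $k+1$ independent routes in a $(k,\rho)$-robust network $\cN=(D,G,s,t)$ that has a route $P$ as in \ref{clean}. Let $\cK$ consist of:
\begin{itemize}
\item the vertex sets of those components of the subgraph of $G$ induced on the non-plain internal vertices that meet $P$; and
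\item the sets $\{p\}$, for each plain internal vertex $p$ of $P$.
\end{itemize}
Each has diameter less than $C$. Let $\cN^*$ be obtained by collapsing $\cK$; it is $(k,\rho)$-robust by \ref{contract}. The image of $P$ includes a route $Q$, and all vertices of $Q$ are isolated in the graph $G^*$ of $\cN^*$.

\claim{1}{$\cN^*$ has $k+1$ independent routes.}

By \ref{residual}, the residual network of $\cN^*$ with respect to $Q$ is $(k-1,\rho)$-robust, so by induction it has $k$ independent routes. Since edges can be traversed in both directions, we may shorten these routes until no edge of $G^*$ joins two non-consecutive vertices of one of them.
Let $F$ be their union. Then $F$ is $(k-1,0)$-robust, and so $F^+$ is $(k,0)$-robust by \ref{residual}. By Menger's theorem, $F^+$ includes $k+1$ internally disjoint routes.

Suppose that an edge $uv$ of $G^*$ joins two of them. Then $u,v\notin V(Q)$, and so $u,v$ both lie on routes of $F$. From the choice of these routes, $u,v$ are consecutive on one of them, say with $u$ first.
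Now $uv$ is the only arc of $F$ with tail $u$, and hence it is the only arc of $F^+$ with tail $u$. So the route of $F^+$ through $u$ also contains $v$, a contradiction. This proves (1).

\medskip

Since the members of $\cK$ are connected, the routes of (1) lift to $k+1$ internally disjoint routes of $\cN$, and each member of $\cK$ meets at most one of them. Suppose that an edge $uv$ of $G$ joins two of these routes.
Then neither $u$ nor $v$ is plain. So if one of them belonged to a member of $\cK$, the other would belong to the same member, which is impossible. Hence $uv$ is an edge of $G^*$ joining two of the routes of (1), a contradiction.
This proves \ref{netthm}, and hence \ref{main2}.~\bbox

\section{What is left?}

\subsection*{Degree three and distance three}
Consider the weak conjecture for graphs of maximum degree at most $\Delta$, where $\Delta\ge3$. It is true when $c\le2$, and by \ref{main1} it is false when $c\ge3$, with the possible exception of $c=\Delta=3$.
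We have not been able to decide that case. (Conjecture~\ref{conj} itself is false there, by~\cite{nss1}.) Do sufficiently many disjoint $S$--$T$ paths in a subcubic graph force three $S$--$T$ paths pairwise at distance at least three?

\subsection*{The radius}
The number of balls in \ref{main2} is best possible, but we have no reason to think that the radius is. Can $\ell$ be taken to be polynomial in $k$, or even an absolute constant?

\end{document}
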